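\documentclass{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\N{\mathbb N}
\def\X{\mathcal X}
\def\A{\mathcal A}
\def\Sy{\mathcal S}
\def\e{\mathrm e}
\def\d{\mathrm d}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{The critical Lebesgue exponent for singular continuous\\
spectrum of Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the Lebesgue exponent at which singular continuous spectrum appears for
Schr\"odinger operators $-\Delta+V$ in $\R^d$, $d\ge2$. Ionescu and Schlag proved that
there is none if $V\in L^{(d+1)/2}$. They asked where the transition occurs, and
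recorded Simon's conjecture that it occurs at $L^d$. We construct smooth real
potentials which belong to $L^q$ for every $q>(d+1)/2$ and whose singular continuous
spectrum is $[0,\infty)$. Their distribution functions exceed the weak-$L^{(d+1)/2}$
bound by at most an arbitrarily slowly growing factor. As an application, we show that
for each finite $q>(d+1)/2$ the potentials whose wave operators exist but are not
asymptotically complete are dense in $L^q$.
\end{abstract}

\tableofcontents

%--------------------------------------------------------------------------------------
\section{Introduction and main results}\label{sec_intro}
%--------------------------------------------------------------------------------------

A large part of scattering theory is devoted to finding how small a real potential $V$
must be at infinity for the continuous spectrum of $H_V:=-\Delta+V$ in $L^2(\R^d)$ to
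resemble that of $-\Delta$. For pointwise bounds, the critical power is known. The
condition $V=O(|x|^{-1-\varepsilon})$ implies asymptotic completeness \cite{Ag75}, while
decay at or slightly below the Coulomb rate allows embedded eigenvalues
\cite{Nab86,Sim97,vNW29} and singular continuous spectrum \cite{Kis05} (see also the
survey \cite{DK07}). For Lebesgue norms in dimension $d\ge2$, the curvature of the sphere
comes into play. After the work of Goldberg and Schlag \cite{GS04}, Ionescu and Schlag
\cite[Thm.~1.3]{IS06} proved that the wave operators exist and are complete, and that
$\sigma_{\rm sc}(H_V)=\varnothing$, if $V\in L^q(\R^d)$ with $d/2\le q\le(d+1)/2$ and
$q>1$. In the same range there are no positive eigenvalues, by a theorem of Koch and
Tataru \cite{KT06}. An example of Ionescu and Jerison \cite{IJ03}, revisited in
\cite{Cue20,FS17}, has a positive eigenvalue and lies in $L^q$ for all $q>(d+1)/2$.

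The corresponding question for singular continuous spectrum has remained open. The
radial versions of Kiselev's examples \cite{Kis05} give such spectrum for $q>d$, which
leaves the range $(d+1)/2<q\le d$. Ionescu and Schlag raised the problem of locating the
transition after Proposition 1.4 of \cite{IS06}, where they also report Simon's belief
that it takes place at $q=d$. We show in this paper that it takes place at $q=(d+1)/2$,
in every dimension $d\ge2$. More precisely, for any positive nondecreasing unbounded
function $h$, we construct a real $V\in C^\infty(\R^d)$ such that
$$
\big|\{x:|V(x)|>t\}\big|\le h(1/t)\,t^{-(d+1)/2}\quad\hbox{for all $t>0$,}
\qquad\hbox{and}\qquad
\sigma_{\rm sc}(H_V)=[0,\infty).
$$
In $\R^3$, for instance, the condition $V\in L^2$ excludes singular continuous spectrum,
and the condition $V\in\bigcap_{q>2}L^q$ does not.

Several ideas are borrowed from earlier work. Producing a singular continuous measure by
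splitting embedded eigenvalues again and again is the strategy of Kiselev \cite{Kis05}.
Damping a standing plane wave with an oscillating potential of size
$(|x_1|+|x'|^2)^{-1}$ is the mechanism of \cite{IJ03,FS17}. We also use a classical
Carleman estimate \cite[Sec.~14.7]{Hor83}. Our gluing argument, in which an
underdetermined system is solved in a shell up to a finite-dimensional obstruction,
follows the pattern of Corvino's construction \cite{Cor00} in general relativity. A
related perturbative construction, of media invisible for finitely many incident and
scattering directions, is given in \cite{BCN15}.

The difficulty absent from the one-dimensional problem is that an eigenfunction must not
radiate in any direction. This imposes infinitely many conditions on $V$ for each
eigenvalue, and they have to be met for eigenvalues which are arbitrarily close. We deal
with it by giving each eigenfunction its own tail of plane waves. A small potential
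placed in a distant shell can then act on each tail separately and cancel the radiation.
For two functions with equal energies a single condition survives, the conservation of
their Wronskian flux.

The argument is organised as follows. In Section \ref{sec_prelim}, we choose the
directions of the plane waves (Lemmas \ref{lemma_generic} and \ref{lemma_zeros}) and
solve the equation $(H_V-k^2)u=f$ with polynomial bounds (Lemma \ref{lemma_solve}). In
Section \ref{sec_waves}, we show how to attenuate finitely many plane waves at once, and
how to add a new one which avoids a given ball (Lemma \ref{lemma_operations}).

In Section \ref{sec_gluing}, we prove the gluing result, Theorem \ref{thm_gluing}. In
Section \ref{sec_eigen}, we use it to turn approximate solutions into eigenfunctions
(Lemma \ref{lemma_continuation}), and then to create or split an embedded eigenvalue by
changing the potential only near infinity (Theorem \ref{thm_splitting}). Section
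\ref{sec_sc} contains the main result, Theorem \ref{thm_main}, and its consequence for
wave operators, Corollary \ref{cor_dense}.

We mention two questions which are not settled here. Our potentials need not belong to
the weak space $L^{(d+1)/2,\infty}$ itself. Also, the failure of asymptotic completeness
that we obtain comes from the singular continuous subspace, in contrast with the
additional scattering channels found by Yafaev \cite{Yaf79} for anisotropic potentials.
We do not know whether our wave operators are onto the absolutely continuous subspace.

%--------------------------------------------------------------------------------------
\section{Generic directions and polynomial bounds}\label{sec_prelim}
%--------------------------------------------------------------------------------------

In this section, we fix the wave vectors used throughout the paper, and we prove a
solvability result for potentials of Coulomb size.

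We always assume $d\ge2$. We write $B_r$ for the open ball of radius $r$ centred at $0$,
$\langle x\rangle:=(1+|x|^2)^{1/2}$, $\|\cdot\|$ for the norm of $L^2(\R^d)$, and
$\widehat f(\xi):=\int\e^{-i\xi\cdot x}f(x)\,\d x$. All potentials are real. We denote by
$\X$ the space of real $u\in C^1(\R^d)$ with $\Delta u\in L^\infty_{\rm loc}$. A quantity
is $O(r^{-\infty})$ if it is $O(r^{-M})$ for every $M$.

For $p\in\R^d\setminus\{0\}$, decompose $x=x_\parallel\,p/|p|+y$ with $y\perp p$. For a
finite set $P\subset\R^d\setminus\{0\}$, we set
$$
w_p(x):=\big(1+x_\parallel^2+|y|^4\big)^{1/2},\qquad\omega_P:=\sum_{p\in P}w_p^{-1}.
$$
These functions depend only on the directions of the vectors. We have
$\frac12\langle x\rangle\le w_p\le\langle x\rangle^2$, and the set $\{w_p<T\}$ has
measure at most $CT^{(d+1)/2}$. Therefore
\begin{equation}\label{eq_omega}
\omega_P(x)\le C_P\langle x\rangle^{-1}
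\quad\hbox{and}\quad
\big|\{\omega_P>t\}\big|\le C_P\,t^{-(d+1)/2},\quad t>0.
\end{equation}

Given a sequence of unit vectors $(e_n)_{n\ge1}$, we call \emph{generic} any set
$P=\{\pm p_1,\dots,\pm p_l\}$ in which $p_1,\dots,p_l$ are positive rational multiples
of terms $e_n$ with distinct indices.

\begin{Lemma}[Generic directions]\label{lemma_generic}
The sequence $(e_n)$ can be chosen so that any $d$ of its terms are linearly independent
and every generic set $P=\{\pm p_1,\dots,\pm p_l\}$ has the following properties.
\begin{enumerate}
\item[(a)] If $n\in\Z^l$ has at least two nonzero entries, then $|\sum_jn_jp_j|^2$ is
irrational.
\item[(b)] Let $P'=-P'\subset P$ consist of $6d$ vectors of the same length $k$. For each
$\xi\notin P$ with $|\xi|=k$, there is $p\in P'$ such that $|\xi-p+p'|\ne|p'|$ for all
$p'\in P\setminus\{p\}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Take the $e_n$ independent and uniformly distributed. There are countably many
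conditions, so it suffices to check that each one holds almost surely. This is clear for
linear independence. Point (a) follows by induction on the number of nonzero entries,
since the law of $|z+ce_n|^2$ has no atom when $z\ne0$ and $c\ne0$.

Suppose that (b) fails at $\xi$, and choose one vector in each of the $3d$ pairs
$\{\pm p\}\subset P'$. For each chosen $p$ there is $\beta(p)\in P\setminus\{p\}$ with
\begin{equation}\label{eq_blocked}
|\xi+\beta(p)-p|=|\beta(p)|.
\end{equation}
We have $\beta(p)\ne-p$, since otherwise $\xi=p$. Join the pair $\{\pm p\}$ to the pair
$\{\pm\beta(p)\}$ when the latter is in $P'$. Every subgraph of this graph has at most as
many edges as vertices, so the graph is $3$-colourable. Hence there are $d$ chosen
vectors, say $p_1,\dots,p_d$, such that no $\beta(p_j)$, $j\le d$, belongs to
$\{\pm p_1,\dots,\pm p_d\}$.

Fix $\xi$ and the other $l-d$ directions. Since $\xi+\beta(p_j)\ne0$, equation
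\eqref{eq_blocked} confines each $p_j$, $j\le d$, to the intersection of two spheres with
distinct centres. So, for each of the finitely many combinatorial choices, the
semialgebraic set of all possible $(\xi,p_1,\dots,p_l)$ has dimension at most
$$
(d-1)+(l-d)(d-1)+d(d-2)=l(d-1)-1.
$$
Its projection onto the space of the $l$ directions is thus a null set.
\end{proof}

We fix such a sequence. By (a), the vectors $p_1,\dots,p_l$ of a generic set are linearly
independent over $\Z$.

A \emph{frame} is a finite family $F=(P_i)_{i\in I}$ of disjoint sets with generic union
$P$, where $P_i=-P_i$ consists of $6d$ vectors of a common length $k_i$, called a wave
number. We write $\omega_F:=\omega_P$, $S_i:=\{\xi:|\xi|=k_i\}$, and
$$
\Psi_i(x):=\sum_{p\in P_i}\e^{ip\cdot x}.
$$
The function $\Psi_i$ is real and satisfies $-\Delta\Psi_i=k_i^2\Psi_i$. The frame is
\emph{simple} if the $k_i$ are distinct. It is \emph{double} if $I$ contains two indices
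$+$ and $-$ with $k_+=k_-$ and there is no other coincidence. If $F$ is double and
$\delta\ge0$ is rational, $F^\delta$ denotes the frame obtained by dilating the vectors
of $P_-$ to the length $k_-+\delta$. It is simple for small $\delta>0$.

For $p\in P$ we define the polynomial
\begin{equation}\label{def_g}
g_p(\xi):=\prod_{p'\in P\setminus\{p\}}\big(|\xi-p+p'|^2-|p'|^2\big),
\end{equation}
and for a simple frame we set
$$
\Theta(F):=1+\max_{i\in I}\,\max_{\xi\in S_i}\Big(\sum_{p\in P_i}g_p(\xi)^2\Big)^{-1}.
$$
For a double frame we use the convention $\Theta(F):=1$.

\begin{Lemma}\label{lemma_zeros}
\begin{enumerate}
\item[(a)] If $F$ is simple, or if $F$ is double and $i\ne\pm$, then the $g_p$,
$p\in P_i$, have no common zero on $S_i$. In particular, $\Theta(F)<\infty$.
\item[(b)] If $F$ is double, the common zeros on $S_\pm$ of the $g_p$, $p\in P_\pm$, are
the points of $P_\mp$. At these points the gradients of these polynomials span $\R^d$.
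\item[(c)] If $F$ is double, then $\Theta(F^\delta)\le C\delta^{-2}$ for small rational
$\delta>0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a), (b) By Lemma \ref{lemma_generic}(b), a common zero $z\in S_i$ belongs to $P$. If
$z\in P_i$, the factors of $g_{-z}(z)$ are $|2z+p'|^2-|p'|^2$ with $p'\ne-z$. They are
nonzero, directly if $p'=z$ and by Lemma \ref{lemma_generic}(a) otherwise. The only other
possibility is that $F$ is double, $i=\pm$ and $z\in P_\mp$. For $p\in P_\pm$, the factor
of $g_p$ with $p'=-z$ then vanishes at $z$, with gradient $-2p$. The other factors do not
vanish at $z$, by Lemma \ref{lemma_generic}(a). Since $P_\pm$ spans $\R^d$, the claims
follow.

(c) By compactness, $\sum_{p\in P_i}g_p^2$ is bounded below on $S_i$ uniformly in small
$\delta$, except when $i=\pm$ and $\xi=z+\eta$ with $z\in P_\mp$ and $\eta$ small. There,
all factors of $g_p$ are bounded away from $0$, except
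$$
|\eta-p|^2-k_\mp^2=|\eta|^2-2\eta\cdot p+k_\pm^2-k_\mp^2.
$$
Let $\mu$ be the largest modulus of this expression over $p\in P_\pm$. Comparing $p$ with
$-p$ gives $|\eta|\le C\mu$, and then $|k_+^2-k_-^2|\le C\mu$. So $\mu\ge c\,\delta$.
\end{proof}

The next lemma holds whether or not $k^2$ is close to an eigenvalue or a resonance,
because no radiation condition is imposed.

\begin{Lemma}[Polynomial bounds]\label{lemma_solve}
Let $K>0$ and let $J\subset(0,\infty)$ be compact. There are $s,C>0$ with the following
property. If $V$ is smooth with $|V|\le K\langle x\rangle^{-1}$, if $k\in J$ and $r\ge1$,
and if $f\in L^\infty$ is real and vanishes outside $B_r$, then there is $u\in\X$ with
$$
(H_V-k^2)u=f\quad\hbox{and}\quad\|u\|_{C^1(B_r)}\le Cr^s\|f\|_\infty.
$$
\end{Lemma}

\begin{proof}
We start from the estimate \cite[Sec.~14.7]{Hor83}
\begin{equation}\label{eq_Carleman}
2k\sqrt n\,\big\||x|^n\varphi\big\|\le\big\||x|^{n+1}(\Delta+k^2)\varphi\big\|,
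\quad\varphi\in C^\infty_{\rm c}(\R^d\setminus\{0\}),~n\ge1.
\end{equation}
To verify it, put $|x|=\e^t$ and $v:=|x|^{n+(d-2)/2}\varphi$. The right-hand side is the
norm of $(T-2n\partial_t)v$ in $L^2(\R\times\mathbb S^{d-1})$, where
$T:=\partial_t^2+\Delta_{\mathbb S^{d-1}}+n^2-(d-2)^2/4+k^2\e^{2t}$. The square of this
norm is at least $-4n\re\langle Tv,\partial_tv\rangle=4nk^2\|\e^tv\|^2$, which is
\eqref{eq_Carleman}.

Let $x_0:=0$ and $|x_1|=3$. Take smooth cutoffs $0\le\zeta_j\le1$, equal to $0$ for
$|x-x_j|\le1/4$ and to $1$ for $|x-x_j|\ge1/2$. For $\varphi\in C^\infty_{\rm c}(\R^d)$,
set
$$
Y_j:=\big\||x-x_j|^n\zeta_j\varphi\big\|,\qquad
G:=\big\|\langle x\rangle^{n+1}(H_V-k^2)\varphi\big\|.
$$
We apply \eqref{eq_Carleman}, centred at $x_j$, to $\zeta_j\varphi$. Using
$|x-x_j||V|\le4K$ and an interior elliptic estimate for $[\Delta,\zeta_j]\varphi$, we get
$$
2k\sqrt n\,Y_j\le C_nG+4KY_j+C\|\varphi\|_{L^2(x_j+B_1)}\le C_nG+4KY_j+CY_{1-j},
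$$
with $C$ independent of $n$. We add the two inequalities and fix $n$ large. This gives
$\|\varphi\|\le Y_0+Y_1\le CG$. By the Hahn--Banach theorem, there is a real solution $u$
with $\|\langle x\rangle^{-n-1}u\|\le C\|f\|$. Interior elliptic estimates on unit balls
give the claim with $s=n+1+d/2$.
\end{proof}

%--------------------------------------------------------------------------------------
\section{Attenuation and insertion of plane waves}\label{sec_waves}
%--------------------------------------------------------------------------------------

In this section, we construct potentials of size $O(\omega_P)$ which change the
amplitudes of finitely many standing plane waves in a prescribed way. We begin with a
general asymptotic construction depending on a large parameter $r$.

\begin{Lemma}[Prescribed amplitudes]\label{lemma_WKB}
Let $P$ be generic. Suppose that for each large $r$ we are given a compact set
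$Z\subset\{|x|>r\}$ and smooth functions $a_p=\overline{a_{-p}}$,
$b_p=\overline{b_{-p}}$, $p\in P$, with
$$
\Delta a_p+2ip\cdot\nabla a_p=b_p\,\overline{a_p},\qquad\supp b_p\subset Z.
$$
Assume that on $Z$, with constants independent of $r$,
$$
a_p\ne0,\qquad|\partial^\alpha a_p|\le C_\alpha|a_p|\,r^{-|\alpha|/2},\qquad
|\partial^\alpha b_p|\le C_\alpha\,\omega_P\,r^{-|\alpha|/2}.
$$
Then, for every $M$ and all $r\ge r_M$, there are real smooth functions $U$ and
$u_p=u_{-p}$ such that $U$ and $u_p-2\re(a_p\e^{ip\cdot x})$ are supported in $Z$, and
$$
|U|\le K\omega_P,\qquad|u_p|\le3|a_p|,\qquad
\big|(H_U-|p|^2)u_p\big|\le r^{-M}|a_p|.
$$
Here $K:=C_0\#P+1$ is independent of $M$. For fixed $M$ and $C_\alpha$, the same $r_M$
works for all generic sets with the same directions and sufficiently close lengths.
\end{Lemma}

\begin{proof}
Let $\Sy^n$ be the class of $r$-dependent smooth functions $b$ supported in $Z$ with
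$|\partial^\alpha b|\le C'_\alpha\,\omega_P\,r^{-(n+|\alpha|)/2}$ for all $\alpha$. Since
$\omega_P\le C/r$ on $Z$, we have $\Sy^n\Sy^{n'}\subset\Sy^{n+n'+2}$. Moreover
$a_p\Sy^n=\overline{a_p}\,\Sy^n$, and a derivative maps this class into $a_p\Sy^{n+1}$.
Let $\Gamma$ be the group generated by $2P$. By Lemma \ref{lemma_generic}(a),
\begin{equation}\label{eq_nonres}
\xi\in p+\Gamma,\quad\xi\ne\pm p\quad\Longrightarrow\quad|\xi|\ne|p|.
\end{equation}

We consider finite sums
$$
U=\sum_{p\in P}U_p\,\e^{2ip\cdot x},\qquad
u_p=2\re\big(a_p\e^{ip\cdot x}\big)
+\sum_{\xi\in(p+\Gamma)\setminus\{\pm p\}}c_{p,\xi}\,\e^{i\xi\cdot x},
$$
with $U_p\in b_p+\Sy^1$ and $c_{p,\xi}\in a_p\Sy^0$, and with conjugate coefficients at
opposite frequencies. Collecting frequencies, we write
$(H_U-|p|^2)u_p=\sum_\xi R_{p,\xi}\e^{i\xi\cdot x}$. For $U_p=b_p$ and $c_{p,\xi}=0$, we
have $R_{p,\xi}\in a_p\Sy^0$ and $R_{p,\pm p}=0$.

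Suppose that all $R_{p,\xi}$ are in $a_p\Sy^n$. First subtract $R_{p,p}/\overline{a_p}$
from $U_p$, for every $p$. A frequency $2p'\pm p$ with $p'\in P\setminus\{\pm p\}$ is
never equal to $p$ or $-p$. So the new $R_{p,\pm p}$ lie in $a_p\Sy^{n+2}$, and the other
coefficients remain in $a_p\Sy^n$. Next, using \eqref{eq_nonres}, subtract the new
$R_{p,\xi}/(|\xi|^2-|p|^2)$ from $c_{p,\xi}$ for $\xi\ne\pm p$. The terms created by this
correction contain a derivative of it or a factor $U$. Hence all coefficients are now in
$a_p\Sy^{n+1}$. Both corrections respect the symmetries, and the first is void when
$n=0$.

After finitely many steps we obtain the three estimates for large $r$. Only finitely many
denominators $|\xi|^2-|p|^2$ have been used, and they depend continuously on the lengths.
This gives the last assertion.
\end{proof}

A \emph{system} over a generic set $P$, of radius $r$ and error $\varepsilon$, consists
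of a potential $V\in C^\infty_{\rm c}(B_r)$ and finitely many functions $\psi_i\in\X$
with wave numbers $k_i$, such that $\|(H_V-k_i^2)\psi_i\|_\infty\le\varepsilon$ and
\begin{equation}\label{eq_tail}
\psi_i(x)=\sum_{p\in P,\,|p|=k_i}\gamma_{i,p}\,\e^{ip\cdot x}\quad\hbox{for $|x|\ge r$,}
\qquad\gamma_{i,p}=\gamma_{i,-p}\in[-1,1].
\end{equation}
We call the sum in \eqref{eq_tail} the \emph{tail} of $\psi_i$.

\begin{Lemma}[Attenuation and insertion]\label{lemma_operations}
Fix a generic set $P$ and one of the two operations below. There is $K$ such that, for
every $M$ and all $r\ge r_M$, any system $(V;\psi_i)$ over $P$ of radius $r$ and error
$\varepsilon$ can be changed into a system $(V+U;\psi_i')$ over $P'$, of radius $r^5$ and
error $\varepsilon+r^{-M}(1+\|V\|_\infty)$, as follows.
\begin{enumerate}
\item[(a)] Attenuation with exponent $A>0$. Here $P'=P$, and all tails are multiplied by
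$r^{-A}$.
\item[(b)] Insertion of $p_*\notin P$, where $P':=P\cup\{\pm p_*\}$ is generic. The tails
are unchanged, and there is one more function $\chi$, with tail $2\cos(p_*\cdot x)$. It
satisfies $|\chi|\le K$ on $\R^d$ and $|\chi|\le r^{-M}$ on $B_r$.
\end{enumerate}
In both cases, $U$ is supported in $\{r<|x|<r^5/4\}$ and $|U|\le K\omega_{P'}$. We have
$\psi_i'=\psi_i$ on $B_r$ and $|\psi_i'|\le K\max_p|\gamma_{i,p}|$ outside $B_r$, and all
the new functions equal their tails for $|x|\ge r^5/4$. In (a), $K$ is locally uniform in
the lengths of the vectors, and so is $r_M$ in the sense of Lemma \ref{lemma_WKB}.
\end{Lemma}

\begin{proof}
We apply Lemma \ref{lemma_WKB} to $P'$, with $M+1$ in place of $M$. For $p\in P$ the
amplitudes will satisfy $0<a_p\le1$, with $a_p=1$ near $\overline{B_r}$. We then set
$$
\psi_i':=\psi_i+\tfrac12\sum_p\gamma_{i,p}\big(u_p-2\cos(p\cdot x)\big),
\qquad\chi:=u_{p_*}.
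$$
It remains to choose the amplitudes.

(a) Let $\vartheta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,3]$ and to $1$ on
$[4,\infty)$. Put
$$
\log a_p:=-A(\log r)\,\vartheta\big(\log w_p/\log r\big),\qquad
Z:=\bigcup_{p\in P}\{r^3\le w_p\le r^4\}.
$$
Then $a_p=1$ near $\overline{B_r}$ and $a_p=r^{-A}$ for $|x|\ge2r^4$. Each derivative of
$\log w_p$ in $y$ gains a factor $w_p^{-1/2}$, and each derivative in $x_\parallel$ gains
a factor $w_p^{-1}$. So $a_p$ and
$$
b_p=\Delta\log a_p+|\nabla\log a_p|^2+2ip\cdot\nabla\log a_p
$$
satisfy the required bounds.

(b) Take $a_p:=1$ and $b_p:=0$ for $p\in P$. For $p_*$, we subtract from the plane wave a
free beam which cancels it on $B_r$. Let $k:=|p_*|$, use the coordinates
$(x_\parallel,y)$ of $p_*$, and put $T:=x_\parallel/r^4$ and $Y:=y/r^2$. Choose
$g\in C^\infty_{\rm c}(\R^{d-1})$ equal to $1$ near $0$, and define
$$
\beta_r(T,Y):=(2\pi)^{1-d}\int_{|\eta|\le\sqrt r}\widehat g(\eta)\,\e^{i\phi}\,\d\eta,
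\qquad\phi:=Y\cdot\eta+r^4T\Big(\sqrt{k^2-r^{-4}\eta\cdot\eta}-k\Big).
$$
The function $\beta_r\e^{ip_*\cdot x}$ is annihilated by $\Delta+k^2$. As $r\to\infty$,
$\beta_r$ converges in $C^\infty_{\rm loc}$, in the variables $(T,Y)$, to the free
Schr\"odinger wave $\beta:=\e^{iT\Delta_Y/2k}g$, which tends to $0$ at infinity. Choose
$\zeta(T,Y)\in C^\infty_{\rm c}$ with values in $[0,1]$, equal to $1$ near the compact
set $\{|\beta|\ge1/4\}\cup\{T^2+|Y|^4\le1\}$. Set
$$
a_{p_*}:=1-\zeta\beta_r,\qquad Z:=\supp\nabla\zeta.
$$
Then $(\Delta+2ip_*\cdot\nabla)a_{p_*}$ is supported in $Z$. It equals $r^{-4}$ times a
function of $(T,Y)$ whose derivatives are bounded uniformly in $r$. On $Z$ we have
$|a_{p_*}|\ge1/2$ and $r^4\le w_{p_*}\le Cr^4$. So Lemma \ref{lemma_WKB} applies. Also,
$a_{p_*}$ is uniformly bounded and equals $1$ for $|x|\ge Cr^4$.

Finally, let $x\in B_r$, so that $\zeta=1$. The function $\eta\mapsto\e^{i\phi}$ is
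holomorphic and uniformly bounded on the ball of radius $r$ in $\C^{d-1}$, and equals $1$
at $0$. For $|\eta|\le\sqrt r$ it differs by $O(r^{-n/2})$ from its Taylor polynomial of
degree $n$, whose coefficients are bounded. The Schwartz function
$(2\pi)^{1-d}\,\widehat g$ has integral $1$, and all its higher moments vanish. Hence
$\beta_r=1+O(r^{-\infty})$ and $a_{p_*}=O(r^{-\infty})$ on $B_r$. This bounds both $\chi$
on $B_r$ and the additional error $V\chi$.
\end{proof}

%--------------------------------------------------------------------------------------
\section{Gluing solutions to plane waves}\label{sec_gluing}
%--------------------------------------------------------------------------------------

In this section, we show that solutions which are close to the functions $\Psi_i$ in a
large shell can be made equal to them outside the shell, by adding one small potential.
We first treat the linearised equations.

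Throughout the section, $F$ is a simple or double frame and $\Theta:=\Theta(F)$. For
simple frames, all constants and thresholds depend on $F$ only through $\#I$ and a compact
subset of $(0,\infty)$ containing the wave numbers. For double frames they may depend on
$F$, and we set
$$
\kappa(f):=\int_{\R^d}\big(f_+\Psi_--f_-\Psi_+\big)\,\d x,\qquad f=(f_i)_{i\in I}.
$$

\begin{Lemma}[Local problem]\label{lemma_local}
Let $x_0\in\R^d$, and let the $f_i\in L^\infty$ be real and supported in
$x_0+B_{2\sqrt d}$. If $F$ is double, assume that $\kappa(f)=0$. Then there are a real
$W\in C^\infty(\R^d)$ and $\varphi_i\in\X$, depending linearly on $f$, such that
\begin{equation}\label{eq_linear}
(-\Delta-k_i^2)\varphi_i+W\Psi_i=f_i,\quad i\in I,
\end{equation}
and, for every $n\in\N$, with $C_n$ independent of $x_0$,
$$
|W|+|\varphi_i|+|\nabla\varphi_i|
\le C_n\Theta^{n+2}\|f\|_\infty\langle x-x_0\rangle^{-n}.
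$$
\end{Lemma}

\begin{proof}
It suffices to find complex solutions and take real parts. After a translation we have
$x_0=0$ and $\Psi_i=\sum_{p\in P_i}c_p\e^{ip\cdot x}$, with $|c_p|=1$. We first construct
$\widehat W\in C^\infty_{\rm c}$ such that
\begin{equation}\label{eq_shell}
\widehat{W\Psi_i}(\xi)=\sum_{p\in P_i}c_p\widehat W(\xi-p)=\widehat f_i(\xi),
\quad\xi\in S_i,~i\in I.
\end{equation}

If $F$ is simple, put $W_0:=0$. If $F$ is double, we choose $W_0$ satisfying
\eqref{eq_shell} for $i=\pm$ at the points of $P_\mp$. The points $z-p$, with
$(p,z)\in P_+\times P_-$, are distinct. In terms of
$X_{pz}:=c_pc_{-z}\widehat W_0(z-p)$, the conditions read
$$
\sum_{p\in P_+}X_{pz}=c_{-z}\widehat f_+(z),\qquad
\sum_{z\in P_-}X_{pz}=c_p\widehat f_-(-p).
$$
The prescribed column sums add up to $\int f_+\Psi_-$, and the prescribed row sums to
$\int f_-\Psi_+$. These totals agree since $\kappa(f)=0$. So there is a solution $X$,
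linear in the data, and we obtain $\widehat W_0$ by interpolation with fixed bump
functions.

Set $R_i:=\widehat f_i-\widehat{W_0\Psi_i}$. We claim that there are
$G_p\in C^\infty_{\rm c}(\R^d)$, linear in $f$ and supported in a fixed ball, with
\begin{equation}\label{eq_ideal}
R_i=\sum_{p\in P_i}g_pG_p\quad\hbox{on $S_i$,}\qquad
\|G_p\|_{C^n}\le C_n\Theta^{n+1}\|f\|_\infty.
\end{equation}
Away from common zeros, we take $G_p=R_i\,g_p/\sum_{p'\in P_i}g_{p'}^2$ on $S_i$, and
extend it homogeneously with a radial cutoff. By Lemma \ref{lemma_zeros}, common zeros
occur only for double frames. At each of them $R_i$ vanishes and $d$ of the $g_p$ form
local coordinates, so Taylor's formula gives the representation locally. A fixed
partition of unity completes the proof of \eqref{eq_ideal}.

Now define
$$
\widehat W(\eta):=\widehat W_0(\eta)+\sum_{p\in P}\overline{c_p}\,(g_pG_p)(\eta+p).
$$
If $\xi\in S_i$, $p'\in P_i$ and $p\ne p'$, then $g_p(\xi-p'+p)$ contains the factor
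$|\xi|^2-|p'|^2=0$, by \eqref{def_g}. Hence \eqref{eq_shell} follows from
\eqref{eq_ideal}.

By \eqref{eq_shell}, the function
$\widehat\varphi_i:=(\widehat f_i-\widehat{W\Psi_i})/(|\xi|^2-k_i^2)$ is smooth, and
\eqref{eq_linear} holds. Let $\zeta\in C^\infty_{\rm c}$ equal $1$ on a large fixed ball
containing $S_i$ and $\supp\widehat{W\Psi_i}$. The division costs one derivative, so
$\|\zeta\widehat\varphi_i\|_{C^n}\le C_n\Theta^{n+2}\|f\|_\infty$. The remaining part of
$\varphi_i$ is the convolution of $f_i$ with the inverse Fourier transform of
$(1-\zeta)/(|\xi|^2-k_i^2)$. This kernel and its gradient are integrable and rapidly
decreasing at infinity. The estimates follow.
\end{proof}

If $F$ is double and $Q$ is a closed unit lattice cube, we define $\theta^Q$ by
$$
\theta^Q_+:=\Big(\int_Q\Psi_-^2\Big)^{-1}1_Q\Psi_-,\qquad
\theta^Q_i:=0\quad\hbox{for $i\ne+$.}
$$
Then $\kappa(\theta^Q)=1$. Moreover $\|\theta^Q\|_\infty\le C$ uniformly in $Q$, because
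the exponentials in $\Psi_-$ are linearly independent on a cube and a translation changes
only their phases. For each large $r$ we fix a cube
$Q_0\subset\{r/2\le|x|\le3r/4\}$ and write $\theta:=\theta^{Q_0}$. If $F$ is simple, we
put $\theta:=0$.

\begin{Lemma}[Problem in a shell]\label{lemma_shell}
Let $r\ge\max(r_0,\Theta^4)$, and let $\A=\{r_1\le|x|\le r_2\}$ with
$r/4\le r_1\le r/2$ and $3r/4\le r_2\le r$. For real bounded $f$ supported in $\A$ there
are a real smooth $W$, functions $\varphi_i\in\X$ and $\lambda\in\R$, linear in $f$, such
that $W$ and the $\varphi_i$ are supported within distance $2\sqrt r$ of $\A$, and
\begin{gather*}
\|W\|_\infty+\|\varphi_i\|_\infty+|\lambda|\le Cr^{2d}\|f\|_\infty,\\
\big\|(-\Delta-k_i^2)\varphi_i+W\Psi_i-f_i+\lambda\theta_i\big\|_\infty
\le r^{-1}\|f\|_\infty.
\end{gather*}
\end{Lemma}

\begin{proof}
Write $f=\sum_Q1_Qf$, where $Q$ runs over the $O(r^d)$ cubes meeting $\A$. If $F$ is
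simple, we use this decomposition and set $\lambda:=0$. If $F$ is double, we put
$\kappa_Q:=\kappa(1_Qf)$ and $\lambda:=\kappa(f)$, so that
$$
f-\lambda\theta=\sum_Q\big(1_Qf-\kappa_Q\theta^Q\big)
+\sum_Q\kappa_Q\big(\theta^Q-\theta^{Q_0}\big).
$$
Since $d\ge2$, the shell is connected. So each $\theta^Q-\theta^{Q_0}$ is a telescoping
sum along a chain of $O(r^d)$ touching cubes which meet $\A$. This expresses
$f-\lambda\theta$ as a sum of $O(r^{2d})$ pieces of size $O(\|f\|_\infty)$, each
satisfying the assumptions of Lemma \ref{lemma_local}.

In both cases, we solve \eqref{eq_linear} for each piece. We multiply the solution by a
cutoff equal to $1$ on $x_0+B_{\sqrt r/2}$ and supported in $x_0+B_{\sqrt r}$, and add
the results. The first estimate follows, using $\Theta^2\le\sqrt r$ in the simple case.
Each cutoff creates an error at most
$$
C_n\Theta^{n+2}r^{-n/2}\|f\|_\infty\le C_nr^{1/2-n/4}\|f\|_\infty.
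$$
Taking $n$ large gives the second estimate.
\end{proof}

We can now solve the nonlinear problem. In the double case, we allow the two equal wave
numbers to separate slightly.

\begin{Theorem}[Gluing]\label{thm_gluing}
Let $M\in\N$ and $r\ge\max(r_M,\Theta^4)$. Let $F':=F$ if $F$ is simple, and
$F':=F^\delta$ with $0\le\delta\le r^{-6d}$ if $F$ is double. Denote by $k_i'$, $\Psi_i'$
the quantities attached to $F'$. Suppose that $V\in C^\infty_{\rm c}(B_{r/4})$ and
$v_i\in\X$ satisfy
$$
(H_V-k_i'^2)v_i=0\quad\hbox{in $B_r$,}\qquad
\|v_i-\Psi_i'\|_{C^1(B_r\setminus B_{r/4})}\le r^{-5d}.
$$
Then there are $W\in C^\infty_{\rm c}(\{r/4<|x|<r\})$, $\widetilde v_i\in\X$ and
$\lambda\in\R$ such that:
\begin{enumerate}
\item[(a)] $\widetilde v_i=v_i$ on $B_{r/4}$, and $\widetilde v_i=\Psi_i'$ for
$|x|\ge9r/10$.
\item[(b)] $|W|+|\widetilde v_i-\Psi_i'|\le r^{-2}$ for $|x|\ge r/4$.
\item[(c)] $\|(H_{V+W}-k_i'^2)\widetilde v_i-\lambda\theta_i\|_\infty\le r^{-M}$.
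\item[(d)] $\lambda$ depends continuously on $(v_i)$ for the norm of $C^1(B_r)$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Take $\zeta\in C^\infty_{\rm c}(B_{3/4})$ equal to $1$ on $B_{1/2}$. We start from
$v_i^0:=\Psi_i'+\zeta(x/r)(v_i-\Psi_i')$, $W^0:=0$ and $\lambda^0:=0$, and at each step
we define $f^n$ by
$$
(H_{V+W^n}-k_i'^2)v_i^n=f_i^n+\lambda^n\theta_i.
$$
Then $f^0$ is supported in $\{r/2\le|x|\le3r/4\}$ and $\|f^0\|_\infty\le r^{-5d}$.

Let $(W,\varphi,\lambda)$ be given by Lemma \ref{lemma_shell} for $f^n$ and the shell
$\{r/2-2n\sqrt r\le|x|\le3r/4+2n\sqrt r\}$, and let $E_i$ be the error in the second
estimate of that lemma. Set
$$
v_i^{n+1}:=v_i^n-\varphi_i,\qquad W^{n+1}:=W^n-W,\qquad
\lambda^{n+1}:=\lambda^n+\lambda.
$$
We perform $2M$ steps. For large $r$, all corrections are then supported in
$\{r/4<|x|<9r/10\}$, where $V=0$. A direct computation gives
\begin{equation}\label{eq_iteration}
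f_i^{n+1}=-E_i+(k_i'^2-k_i^2)\varphi_i-W^n\varphi_i-W\big(v_i^{n+1}-\Psi_i\big).
\end{equation}
In particular, $f^{n+1}$ is supported in the next shell.

Assume that $\|f^j\|_\infty\le r^{-5d-j/2}$ for $j\le n$. Since
$|\Psi_i'-\Psi_i|\le C\delta r$ on $B_r$, both $W^n$ and $v_i^{n+1}-\Psi_i$ are
$O(r^{-3d})$ on $B_r\setminus B_{r/4}$. So \eqref{eq_iteration} implies
$$
\|f^{n+1}\|_\infty\le\big(r^{-1}+Cr^{-d}\big)\|f^n\|_\infty\le r^{-1/2}\|f^n\|_\infty.
$$
The last iterate therefore satisfies (a)--(c). It is obtained from the $v_i$ by finitely
many fixed bounded linear operations and products, which gives (d).
\end{proof}

%--------------------------------------------------------------------------------------
\section{Creation and splitting of embedded eigenvalues}\label{sec_eigen}
%--------------------------------------------------------------------------------------

In this section, we introduce a class of potentials with finitely many marked embedded
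eigenvalues, and we show that within this class an eigenvalue can be created or split.

Fix $N:=15d$, and write $[\psi]_r:=1_{B_r}\psi$. For a frame $F$, an \emph{$F$-system}
of radius $r$ is a system whose tails are the functions $r^{-N}\Psi_i$. A family
$(V;\psi_i)_{i\in I}$, with $V$ smooth and $\psi_i\in L^2(\R^d)$, is \emph{admissible}
for a simple frame $F$ if $\langle x\rangle V$ is bounded and there are radii
$r_n\to\infty$ and $F$-systems $(1_{B_{r_n}}V;\psi_i^n)$, of radius $r_n$ and error
$O(r_n^{-\infty})$, such that $[\psi_i^n]_{r_n}\to\psi_i$ in $L^2$.

In that case $(H_V-k_i^2)\psi_i=0$ in the sense of distributions, and hence in the
operator sense. We allow $I=\varnothing$, so that each $V\in C^\infty_{\rm c}(\R^d)$ is
admissible for the empty frame.

\begin{Lemma}[Continuation to infinity]\label{lemma_continuation}
Let $F$ be a nonempty simple or double frame, and let $K_0,L>0$. There are
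$K,M,r_0,\delta_0>0$ with the following property. Let $F':=F$ in the simple case, and
$F':=F^\delta$ with $0<\delta\le\delta_0$ in the double case. Let $(V;\psi_i)$ be an
$F'$-system of radius $r\ge r_0$ and error $r^{-M}$, and assume that
$$
|V|\le K_0\langle x\rangle^{-1},\qquad\Theta(F')\le r^L.
$$
Then there is a family $(V';\psi_i')$, admissible for $F'$, such that
$$
V'=V~\hbox{on $B_r$,}\qquad|V'|\le K\omega_F~\hbox{outside $B_r$,}\qquad
\big\|\psi_i'-[\psi_i]_r\big\|\le r^{-1}.
$$
\end{Lemma}

\begin{proof}
Let $K\ge2$ be valid in Lemma \ref{lemma_operations}(a) for $A=4N$. This attenuation
turns an $F'$-system of radius $\rho$ into one of radius $\rho^5$, and it changes
$[\psi_i]_\rho$ by $O(\rho^{-N+5d/2})$ in $L^2$. The potentials added below have disjoint
supports outside $B_r$ and are bounded by $K\omega_F$. By \eqref{eq_omega}, a single
exponent $s$ in Lemma \ref{lemma_solve} thus serves for the whole construction. Choose
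integers
$$
M_1\ge5(s+N+5d)+1,\qquad l\ge1\hbox{ with }5^l\ge4L,\qquad M:=5^lM_1+1.
$$
We use all attenuations with accuracy exponent $M$. We choose $\delta_0$ so that $F'$ is
simple and the corresponding threshold $r_M$ is uniform.

We first attenuate $l$ times. For $r_0$ large, this gives an $F'$-system of radius
$\rho\ge\Theta(F')^4$ and error $\rho^{-M_1}$. We then repeat the following step.

Attenuate once, obtaining a system $(V^\sharp;\psi_i^\sharp)$ of radius $R:=\rho^5$ and
error $2\rho^{-M_1}$, with $\supp V^\sharp\subset B_{R/4}$. By Lemma \ref{lemma_solve},
there are $u_i\in\X$ such that $\psi_i^\sharp-u_i$ is an exact solution and
$$
\|u_i\|_{C^1(B_R)}\le CR^s\rho^{-M_1}\le R^{-N-5d}.
$$
Apply Theorem \ref{thm_gluing}, for the simple frame $F'$, to
$v_i:=R^N(\psi_i^\sharp-u_i)$. Then $(V^\sharp+W;R^{-N}\widetilde v_i)$ is an
$F'$-system of radius $R$ and error $R^{-M_1}$. We have $|W|\le K\omega_F$, since
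$|W|\le R^{-2}$ and $\supp W\subset B_R$. The truncated functions change in this step by
at most $\rho^{-2}$ in $L^2$.

The potentials stabilise on every ball, and the truncated functions converge in $L^2$,
with the stated bounds. Finally, $F'$ is fixed during the iteration while $R\to\infty$.
So we may let the accuracy exponent in Theorem \ref{thm_gluing} tend slowly to infinity.
The errors are then $O(R^{-\infty})$, and the limit is admissible.
\end{proof}

The following theorem is the inductive step of our construction. Its main feature is that
the bound $K\omega_{P'}$ is fixed before the radius $\rho$ is chosen.

\begin{Theorem}[Creation and splitting]\label{thm_splitting}
Let $(V;\psi_i)_{i\in I}$ be admissible, with wave numbers $k_i$ and all $\psi_i\ne0$.
Fix either (a) a rational $k>0$ different from all $k_i$, or (b) an index $j\in I$. There
are $K>0$ and a generic set $P'$ such that, for every $\tau>0$, one can find $\rho>1/\tau$
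and an admissible family $(V';\psi_i')_{i\in I'}$, with wave numbers $k_i'$, satisfying
$$
V'=V\quad\hbox{on $B_\rho$,}\qquad|V'|\le K\omega_{P'}\quad\hbox{outside $B_\rho$,}
$$
and the following, where $+$ and $-$ denote new indices.
\begin{enumerate}
\item[(a)] $I'=I\cup\{+\}$, $k_+'=k$ and $\psi_+'\ne0$.
\item[(b)] $I'=(I\setminus\{j\})\cup\{+,-\}$, $k_+'=k_j<k_-'<k_j+\tau$, and
$$
\big\|\psi_+'+\psi_-'-2\psi_j\big\|<\tau,\qquad
\Big|\|\psi_\pm'\|-\sqrt2\,\|\psi_j\|\Big|<\tau.
$$
\end{enumerate}
In both cases, $k_i'=k_i$ and $\|\psi_i'-\psi_i\|<\tau$ for $i\in I\cap I'$.
\end{Theorem}

\begin{proof}
We prove (b) in four steps, and then indicate the changes for (a). Choose a double frame
$F$ indexed by $I'$, with wave numbers $k_i$ for $i\ne\pm$ and $k_\pm:=k_j$. Choose also
a vector $p_*$ of length $k_j$. We take their directions among the $e_n$, distinct from
each other and from those of the given family. Let $P'$ be the generic set of all the old
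and new vectors, and let $l:=3d\,\#I'$. From now on, $\Psi_i$ refers to $F$.

We let $\rho\to\infty$ along the radii in the definition of admissibility, and we set
$r:=\rho^{5^{l+2}}$. All asymptotic statements refer to this limit.

\emph{Step 1: new tails.} Starting from the given system of radius $\rho$, we apply Lemma
\ref{lemma_operations} $l+2$ times. We insert $p_*$. We attenuate with
$A:=5^{l+1}(N+6d)$, which multiplies all present tails by $r^{-N-6d}$. Then we insert the
$l$ pairs of vectors of $F$, one after another. Letting the accuracy exponents tend
slowly to infinity, we obtain a system of radius $r$ and error $O(r^{-\infty})$.

Its potential $V^\sharp$ is supported in $B_{r/4}$, equals $V$ on $B_\rho$, and is
bounded by $C\omega_{P'}$ elsewhere, with $C$ independent of $\rho$. So Lemma
\ref{lemma_solve} applies to $V^\sharp$ with an exponent $s$ independent of $\rho$.

Let $\psi_i^\sharp$ and $\chi^\sharp$ be the functions coming from the $\psi_i$ and from
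$p_*$. For $i\in I'$, let $\Xi_i$ be the sum of the functions inserted for the pairs in
$P_i$. The $\Xi_i$ are uniformly bounded, and for $|x|\ge r/4$ we have
\begin{equation}\label{eq_new_tails}
\Xi_i=\Psi_i,\qquad
|\psi_i^\sharp|+|\nabla\psi_i^\sharp|+|\chi^\sharp|+|\nabla\chi^\sharp|\le Cr^{-N-6d}.
\end{equation}
Furthermore, $|\psi_i^\sharp|\le C\rho^{-N}$ for $\rho\le|x|\le\rho^{25}$, and
$|\psi_i^\sharp|\le Cr^{-N-6d}$ beyond. Since $2N>25d$, it follows that
$[\psi_i^\sharp]_r\to\psi_i$ in $L^2$.

The function $\chi^\sharp$ tends to $0$ locally uniformly, and equals $2\cos(p_*\cdot x)$
for $\rho^5/4\le|x|<\rho^5$. So $\|[\chi^\sharp]_r\|\to\infty$. Let $\chi:=c\chi^\sharp$,
with $c>0$ chosen so that $\|[\chi]_r\|=\|\psi_j\|$. Then $c\to0$, and $[\chi]_r\to0$
weakly in $L^2$.

\emph{Step 2: separation of the energies.} For $t\in[0,2]$, define
$$
u_+:=\psi_j^\sharp+\chi+r^{-N}\Xi_+,\qquad
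u_-:=\psi_j^\sharp-t\chi+r^{-N}\Xi_-,
$$
and $u_i:=\psi_i^\sharp+r^{-N}\Xi_i$ for $i\ne\pm$. These functions have uniformly
bounded $L^2$ norms on unit balls, and $(H_{V^\sharp}-k_i^2)u_i=O(r^{-\infty})$. By
interior estimates they are uniformly bounded. Put $L:=s+N+7d$, choose a rational
$\delta\in[r^{-L},2r^{-L}]$, and let $k_i'$, $\Psi_i'$ be attached to $F^\delta$. Then
$$
\big\|(H_{V^\sharp}-k_i'^2)u_i\big\|_{L^\infty(B_r)}\le C\delta.
$$
By Lemma \ref{lemma_solve}, we can subtract from the $u_i$ corrections of size
$O(r^{-N-7d})$ in $C^1(B_r)$ which make them exact solutions in $B_r$. Solving separately
for the constant term and for the coefficient of $t$, we take these corrections affine in
$t$. Let $v_i$ be the corrected functions multiplied by $r^N$. By \eqref{eq_new_tails},
$$
\|v_i-\Psi_i'\|_{C^1(B_r\setminus B_{r/4})}=O(r^{-6d}).
$$
So Theorem \ref{thm_gluing} applies to the double frame $F$, with any fixed integer
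$M\ge L$. It yields $W$, $\widetilde v_i$, and a continuous function $\lambda(t)$. The
functions $\widetilde\psi_i:=r^{-N}\widetilde v_i$ satisfy, in $L^2$ and uniformly in
$t$,
\begin{equation}\label{eq_limits}
[\widetilde\psi_+]_r=\psi_j+[\chi]_r+o(1),\qquad
[\widetilde\psi_-]_r=\psi_j-t[\chi]_r+o(1),
\end{equation}
and $[\widetilde\psi_i]_r=\psi_i+o(1)$ for $i\ne\pm$.

\emph{Step 3: removal of the obstruction.} Let $H:=H_{V^\sharp+W}$. Near $\partial B_r$
the functions $\widetilde v_\pm$ coincide with the free solutions $\Psi_\pm'$. We apply
Green's formula to both pairs and subtract. The boundary terms cancel, and we get
\begin{align*}
&\int_{B_r}\Big(\widetilde v_-(H-k_+'^2)\widetilde v_+
-\widetilde v_+(H-k_-'^2)\widetilde v_-\Big)\\
&=\big(k_-'^2-k_+'^2\big)\int_{B_r}\big(\widetilde v_+\widetilde v_--\Psi_+'\Psi_-'\big).
\end{align*}
By Theorem \ref{thm_gluing}(b), we have $\int\theta_+\widetilde v_-=1+o(1)$. So, by
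Theorem \ref{thm_gluing}(c), the left-hand side is
$\lambda(t)(1+o(1))+O(r^{N+d-M})$. The last term is $o(\delta r^{2N})$, because $M\ge L$
and $N>d$. On the right-hand side, $\int_{B_r}\Psi_+'\Psi_-'=O(r^d)$, and
\eqref{eq_limits} determines the other term. Thus, uniformly in $t\in[0,2]$,
$$
\lambda(t)\big(1+o(1)\big)
=\big(k_-'^2-k_+'^2\big)\,r^{2N}\Big((1-t)\|\psi_j\|^2+o(1)\Big).
$$
For large $\rho$ we have $\lambda(0)>0>\lambda(2)$. We fix $t$ with $\lambda(t)=0$. The
same formula shows that $t=1+o(1)$.

\emph{Step 4: conclusion.} For this $t$, the family $(V^\sharp+W;\widetilde\psi_i)$ is an
$F^\delta$-system of radius $r$ and error $r^{-M}$. Its potential is bounded by
$K_0\langle x\rangle^{-1}$, with $K_0$ independent of $\rho$ and $M$. By Lemma
\ref{lemma_zeros}(c), we have $\Theta(F^\delta)\le r^{2L+1}$. We take $M$ as large as
Lemma \ref{lemma_continuation} requires for the data $F$, $K_0$ and $2L+1$. That lemma
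gives an admissible family $(V';\psi_i')$ with the required bound on $V'$. By
\eqref{eq_limits},
$$
\psi_\pm'=\psi_j\pm[\chi]_r+o(1),\qquad\psi_i'=\psi_i+o(1)\quad(i\ne\pm).
$$
Since $[\chi]_r$ has norm $\|\psi_j\|$ and tends weakly to $0$, all the assertions of (b)
hold for $\rho$ large.

For (a), we take $F$ simple, with wave numbers $k_i$ and $k_+:=k$, and we take
$|p_*|=k$. In Step 1 we normalise $\chi$ by $\|[\chi]_r\|=1$. In Step 2 we set
$u_+:=\chi+r^{-N}\Xi_+$ and keep the wave numbers unchanged. Step 3 is not needed, since
$\theta=0$. In Step 4 the number $\Theta(F)$ is fixed, and $\|\psi_+'\|\to1$.
\end{proof}

%--------------------------------------------------------------------------------------
\section{Application to singular continuous spectrum}\label{sec_sc}
%--------------------------------------------------------------------------------------

In this section, we iterate Theorem \ref{thm_splitting} to prove the main result, and we
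deduce its consequences for scattering theory.

\begin{Theorem}[Singular continuous spectrum]\label{thm_main}
Let $d\ge2$, let $V_0\in C^\infty_{\rm c}(\R^d)$ be real, let $\rho_0>0$, and let
$h:[0,\infty)\to(0,\infty)$ be nondecreasing and unbounded. There is a real
$V\in C^\infty(\R^d)$, equal to $V_0$ on $B_{\rho_0}$, such that
\begin{equation}\label{eq_main}
|V(x)-V_0(x)|\le\frac{h(|x|)}{\langle x\rangle},\qquad
\big|\{|V-V_0|>t\}\big|\le\frac{h(1/t)}{t^{(d+1)/2}}
\end{equation}
for all $x\in\R^d$ and $t>0$, and such that $\sigma_{\rm sc}(H_V)=[0,\infty)$.
\end{Theorem}

\begin{proof}
We may assume that $\supp V_0\subset B_{\rho_0}$ and $h(|x|)\le\langle x\rangle^{1/2}$.
Let $(J_\nu)_{\nu\ge1}$ enumerate the bounded open intervals with positive rational
endpoints.

We start from $V_0$ with the empty frame, and proceed in rounds. In round $\nu$, we
create an eigenfunction with a new wave number in $J_\nu$. We then split once, one after
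another, all the marked eigenfunctions present at that moment. The eigenfunction created
in round $\nu$ and its descendants form the $\nu$-th family. Let $m(i)$ be the number of
splittings leading to the index $i$.

After $n$ operations we have a potential $V_n$ and $n$ marked eigenfunctions with
distinct eigenvalues $E_{n,i}$. We denote by $\phi_{n,i}$ their normalisations, which are
orthonormal. For each family already created, the vector
$$
\Phi_{n,\nu}:=\sum_{i\text{ in family }\nu}2^{-m(i)/2}\phi_{n,i}
$$
has norm $1$. Choose $\varepsilon_n\in(0,2^{-n}]$ so that the intervals
$D_{n,i}:=(E_{n,i}-\varepsilon_n,E_{n,i}+\varepsilon_n)$ are disjoint.

Let $K_n\omega_n$ and $\rho_n$ be the bound and the radius given by Theorem
\ref{thm_splitting} in the $n$-th operation. The bound does not depend on $\tau$. By
taking $\tau$ small, we keep all marked eigenfunctions nonzero and ensure the following.
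\begin{enumerate}
\item[(i)] $\rho_n>\rho_{n-1}+1$, and $2\rho_n^{-1/2}\le\varepsilon_{n-1}(n-1)^{-2}$ if
$n\ge2$.
\item[(ii)] $K_n\omega_n(x)\le h(|x|)\langle x\rangle^{-1}$ for $|x|\ge\rho_n$, and for
all $t>0$
$$
\big|\{x:|x|\ge\rho_n,~K_n\omega_n(x)>t\}\big|\le2^{-n}h(1/t)\,t^{-(d+1)/2}.
$$
\item[(iii)] The wave numbers of the $\nu$-th family remain in $J_\nu$.
\item[(iv)] $\|\Phi_{n,\nu}-\Phi_{n-1,\nu}\|\le2^{-n}$ for each family created earlier.
\end{enumerate}
Condition (ii) follows from \eqref{eq_omega}. Indeed, the set in question is empty unless
$1/t\ge c_n\rho_n$, with $c_n>0$ independent of $\rho_n$, and then $h(1/t)$ is as large as
we wish. Condition (iv) can be met because a splitting replaces a normalised
eigenfunction $\phi$ by $\phi_\pm$, with $(\phi_++\phi_-)/\sqrt2$ arbitrarily close to
$\phi$.

Define $V$ by $V:=V_n$ on $B_{\rho_{n+1}}$. Then $V$ is smooth, $V=V_0$ on $B_{\rho_1}$,
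and $|V|\le K_n\omega_n$ for $\rho_n\le|x|<\rho_{n+1}$. So (ii) implies \eqref{eq_main}.
By (i) and (ii), we also have $\|V-V_n\|_\infty\le\varepsilon_nn^{-2}$ for $n\ge1$. Let
$\mathsf E$ be the spectral measure of $H_V$. Since
$\|(H_V-E_{n,i})\phi_{n,i}\|\le\varepsilon_nn^{-2}$, we obtain
\begin{equation}\label{eq_concentration}
\big\|\mathsf E(\R\setminus D_{n,i})\phi_{n,i}\big\|\le n^{-2}.
\end{equation}

Fix $\nu$. By (iv), $\Phi_{n,\nu}$ converges to a unit vector $\Phi_\nu$. Let
$\mu:=\|\mathsf E(\cdot)\Phi_\nu\|^2$, and let $\Omega_n$ be the union of the $D_{n,i}$
over the $\nu$-th family. By \eqref{eq_concentration}, we have
$\|\mathsf E(\R\setminus\Omega_n)\Phi_{n,\nu}\|\le1/n$, and so $\mu(\Omega_n)\to1$. Thus
$\mu$ is carried by $\limsup_n\Omega_n$. This set has Lebesgue measure $0$, because
$|\Omega_n|\le2n2^{-n}$. By (iii), it is contained in $\{k^2:k\in\overline{J_\nu}\}$.

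Next, any $E\in\R$ belongs to at most one of the intervals $D_{n,i}$. Hence
\eqref{eq_concentration} gives
$$
\big\|\mathsf E(\{E\})\Phi_{n,\nu}\big\|
\le\max_{i\text{ in family }\nu}2^{-m(i)/2}+\tfrac1n.
$$
The right-hand side tends to $0$, since every eigenfunction is split in every round. So
$\mu$ has no atom, and it is a singular continuous probability measure.

The closed set $\sigma_{\rm sc}(H_V)$ therefore meets $\{k^2:k\in\overline{J_\nu}\}$ for
every $\nu$, and so contains $[0,\infty)$. Conversely,
$\sigma_{\rm sc}(H_V)\subset\sigma_{\rm ess}(H_V)=[0,\infty)$, because $V$ tends to $0$
at infinity.
\end{proof}

Recall that the wave operators are the strong limits of $\e^{itH_V}\e^{it\Delta}$ as
$t\to\pm\infty$. They are called asymptotically complete if their ranges equal the
orthogonal complement of the eigenvectors of $H_V$.

\begin{Corollary}\label{cor_dense}
Let $d\ge2$ and $(d+1)/2<q<\infty$. There is a dense set of potentials $V$ in the real
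space $L^q(\R^d)$ with the following properties.
\begin{enumerate}
\item[(a)] $V$ is smooth and belongs to $L^{q'}(\R^d)$ for every $q'>(d+1)/2$.
\item[(b)] $\sigma_{\rm sc}(H_V)=\sigma_{\rm ac}(H_V)=[0,\infty)$.
\item[(c)] The wave operators exist and are not asymptotically complete.
\end{enumerate}
\end{Corollary}

\begin{proof}
Apply Theorem \ref{thm_main} with $h(s):=\log(2+s)$. By \eqref{eq_main}, the number
$t_0:=\|V-V_0\|_\infty$ tends to $0$ as $\rho_0\to\infty$, and for $q'>(d+1)/2$
$$
\int_{\R^d}|V-V_0|^{q'}\le q'\int_0^{t_0}t^{q'-1-(d+1)/2}\log(2+1/t)\,\d t.
$$
The right-hand side is finite and tends to $0$ with $t_0$. Since
$V_0\in C^\infty_{\rm c}(\R^d)$ is arbitrary, this proves (a) and the density.

For the existence of the wave operators we use Cook's criterion. Fix
$q'\in((d+1)/2,d)$ and $f$ with $\widehat f\in C^\infty_{\rm c}(\R^d\setminus\{0\})$. If
$d\ge3$, then $q'>2$, and H\"older's inequality and the dispersive estimate give
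$\|V\e^{it\Delta}f\|\le C|t|^{-d/q'}$. If $d=2$, we use non-stationary phase in a region
$|x|\le c|t|$, together with $|V|\le C\langle x\rangle^{-1/2}$ and $V\in L^{q'}$. For
$|t|\ge1$ this gives
$$
\big\|V\e^{it\Delta}f\big\|\le C|t|^{-1}\big\|1_{\{|x|>c|t|\}}V\big\|+C|t|^{-2}
\le C|t|^{-1-(2-q')/4}.
$$
Both bounds are integrable at infinity. So the wave operators exist, and
$\sigma_{\rm ac}(H_V)=[0,\infty)$. Their ranges lie in the absolutely continuous subspace
of $H_V$, and are thus orthogonal to its singular continuous subspace, which is nonzero.
This proves (b) and (c).
\end{proof}

Together with \cite[Thm.~1.3]{IS06}, Corollary \ref{cor_dense} shows that, for bounded
real potentials and $1\le q<\infty$, the condition $V\in L^q(\R^d)$ excludes singular
continuous spectrum if and only if $q\le(d+1)/2$.

%--------------------------------------------------------------------------------------
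\end{document}
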